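\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amsthm,amssymb,epigraph}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\E}{\mathop{\mathbb{E}}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\s}{\mathbf{s}}
\newcommand{\vals}{\mathbf{v}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\OPT}{\mathrm{OPT}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{observation}{Observation}[section]
\newtheorem{definition}{Definition}[section]
\allowdisplaybreaks

\title{The Price of Private Interdependent Valuations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In an auction with interdependent values, each bidder's value is a function of the private signals of all $n$ bidders. If these functions are public and submodular over signals (SOS), every downward-closed environment admits a truthful $4$-approximation to the optimal welfare. Eden et al.\ (2023) showed that, for a single item, a constant approximation survives when the functions are private as well.

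We show that private valuation functions in general cost more than any constant, and we determine the cost almost exactly. For monotone SOS valuations in downward-closed environments, the best truthful approximation ratio is $\tilde\Theta(\log n)$. No randomized mechanism beats $\Omega(\log n/(\log\log n)^3)$, even for linear valuations, and a new mechanism achieves $O(\log n)$. For monotone valuations that are subadditive over signals, where public functions again allow a $4$-approximation, the best ratio is $2^{\Theta(\sqrt{\log n})}$. Here the lower bound holds for a single item and the upper bound holds in every downward-closed environment.
\end{abstract}

\setlength\epigraphwidth{8cm}
\setlength\epigraphrule{0pt}
\epigraph{\emph{``\ldots the knowledge of the circumstances of which we must make use never exists in concentrated or integrated form\ldots''}}{---F.~A.~Hayek}

\section{Introduction}

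A firm that bids for a set of drilling tracts would revise its bid if it saw its rivals' surveys. The interdependent values model of Milgrom and Weber~\cite{MW} expresses this by giving each bidder $i$ a private signal $s_i$ and a valuation function $v_i(s_1,\dots,s_n)$. Traditionally, the seller is assumed to know the functions $v_i$.

Under this assumption there is a general positive result. Eden, Feldman, Fiat, Goldner and Karlin~\cite{EFFGK} gave a truthful $4$-approximation to the optimal welfare for valuations that are \emph{submodular over signals} (SOS). It works for every downward-closed constraint on the set of winners, and hence for matchings, knapsacks, and combinatorial auctions with single-minded bidders whose bundles are known. Its analysis only needs a random half of the signals to preserve half of each value in expectation, so it also covers valuations that are \emph{subadditive} over signals.

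However, a valuation function encodes a firm's costs and its opinion of its rivals, and a seller rarely knows either. Eden, Goldner and Zheng~\cite{EGZ} therefore made the functions private too, and obtained an $O(\log^2 n)$-approximation for a single item and SOS valuations. Eden, Feldman, Goldner, Mauras and Mohan~\cite{EFGMM} improved this to a constant, also for identical items. Eden, Feldman, Mauras and Mohan~\cite{EFMM} lowered the single-item constant to $5$, and identified approximation in broader settings as a major open problem. Meanwhile, the best lower bound for randomized mechanisms under SOS remained the factor $2$ inherited from public valuations. This line of work points to one question.

\begin{quotation}
\emph{Can the assumption of public valuation functions always be dropped at a constant-factor loss in welfare? If not, how much does it cost?}
\end{quotation}

We show that it cannot, and we find the cost up to lower-order factors. All valuations in this paper are monotone.

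\medskip\noindent\textbf{Main Theorem.}
Consider truthful randomized mechanisms for $n$ bidders with private signals and private valuation functions.
\begin{enumerate}
\item For SOS valuations, some downward-closed environment forces an approximation ratio of $\Omega(\log n/(\log\log n)^3)$, even if the valuations are linear. Every downward-closed environment admits an $O(\log n)$-approximation.
\item For subadditive valuations, a single item already forces a ratio of $2^{\Omega(\sqrt{\log n})}$. Every downward-closed environment admits a $2^{O(\sqrt{\log n})}$-approximation.
\end{enumerate}

\begin{center}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{l|c|c|c}
 & public, downward-closed & private, single item & private, downward-closed\\ \hline
SOS & $\Theta(1)$ \cite{EFFGK} & $\Theta(1)$ \cite{EFGMM} & $\tilde\Theta(\log n)$\\
subadditive & $\Theta(1)$ \cite{EFFGK} & $2^{\Theta(\sqrt{\log n})}$ & $2^{\Theta(\sqrt{\log n})}$
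\end{tabular}
\end{center}

Thus the constant of~\cite{EFGMM} extends neither to all of the environments nor to all of the valuations covered in the public model. The lower bounds rest on incentives alone and allow unlimited computation and communication. In other natural parameters the loss for SOS valuations is polynomial. If at most $k$ bidders can win together, the best ratio is $\Theta(k)$, which is achieved by serving just one bidder. For single-minded bidders and $m$ items, it is $\Omega(m^{1/3}/\log m)$.

Both upper bounds come from one mechanism, which also gives an $O(d\log n)$-approximation for the $d$-self-bounding valuations of~\cite{EFGMM}. For SOS valuations it needs only $n\,\mathrm{polylog}(n)$ value queries. We make no claim about its running time, we have not optimized its large constants, and we leave the $(\log\log n)^3$ gap open.

\subsection{Related Work}

The closest works are~\cite{EGZ,EFGMM,EFMM}. Their SOS guarantees concern one item or identical items. Matroid constraints are treated in~\cite{EFMM} for $d$-critical valuations, where at most $d$ signals can individually lower a value. Two separations between public and private valuations were known, both under single-crossing. One uses valuations that are not SOS~\cite{EGZ}, and the other, due to Feldman~\cite{F26}, applies only to deterministic mechanisms.

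For public SOS valuations and a single item, the factor $4$ was improved in~\cite{AT,LSZ}, and Feldman~\cite{F26} showed that $3$ is tight for universally truthful mechanisms. Loiseau, Mauras and Xu~\cite{LMX} study the complexity of finding the best truthful allocation rule. Subadditivity over signals is used for online problems in~\cite{MMR,FMMR}. The classical impossibility theorems for multi-dimensional types~\cite{JM,JMMZ} concern exact efficiency or deterministic rules, and do not limit randomized approximation.

We borrow several tools. Ignoring the signals of a random set of potential winners is the idea of~\cite{EFFGK}. Using self-bounding to control the total influence of the bidders, and smoothing thresholds at random, follow~\cite{EFGMM}. Our mechanism uses proportionally fair~\cite{EG,Kelly} and $\alpha$-fair~\cite{MoW} allocations, and its analysis uses a case of reverse hypercontractivity~\cite{MOS}. The constraint in our first lower bound is the disjoint-groups constraint from the secretary literature~\cite{BIK}, and its recency weights resemble those of the working-set analysis in~\cite{ST}.

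\subsection{Organization}

Section~\ref{sec:prelim} sets up the model and Section~\ref{sec:ideas} explains the ideas informally. Sections~\ref{sec:lb} and~\ref{sec:ub} prove the lower and upper bounds for SOS valuations. Section~\ref{sec:subadd} treats subadditive valuations.

\section{Model and Preliminaries}\label{sec:prelim}

\subsection{Interdependent Valuations and Truthful Mechanisms}

An \emph{environment} is a public family $\I\subseteq 2^{[n]}$ of sets of bidders that can be served together. It is downward-closed: subsets of feasible sets are feasible. Let $P\subseteq[0,1]^n$ be the convex hull of the indicator vectors of $\I$. The points of $P$ are exactly the marginals of lotteries over $\I$, and $0\le x\le y\in P$ implies $x\in P$.

Bidder $i$ has a private signal $s_i\in S_i$, where $0\in S_i\subseteq\R_+$, and a private valuation function $v_i:S_1\times\dots\times S_n\to\R_+$ that is non-decreasing in every coordinate. Her \emph{type} is $(s_i,v_i)$, and her value for being served is $v_i(\s)$. A mechanism maps reported types to an allocation $x\in P$ and payments $p\in\R^n_+$.

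\begin{definition}[EPIC-IR]
A mechanism is \emph{ex-post incentive compatible and individually rational}, or \emph{truthful}, if at every profile $(\s,\vals)$ the following holds for every $i$. When the others report their true types, the utility $x_iv_i(\s)-p_i$ is maximized by reporting $(s_i,v_i)$, and is non-negative at that report.
\end{definition}

A mechanism is a \emph{$C$-approximation} if $\sum_ix_iv_i(\s)\ge\OPT/C$ at every profile, where $\OPT=\max_{I\in\I}\sum_{i\in I}v_i(\s)$. As in~\cite{EFGMM}, it is \emph{polynomial} if it evaluates the functions $v_i$ at polynomially many signal profiles. We use one sufficient and one necessary condition for truthfulness.

\begin{proposition}[\cite{EGZ}]\label{prop:suff}
Suppose that each $x_i$ is a function of $\s_{-i}$, $\vals_{-i}$ and the number $t=v_i(\s)$, and is non-decreasing in $t$. Then the payments $p_i=t\,x_i(t)-\int_0^tx_i(t')\,dt'$ make the mechanism truthful.
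\end{proposition}

\begin{observation}\label{obs:nec}
In a truthful mechanism, fix the types of all bidders except $i$. If a change of $i$'s type strictly increases her value, then it does not decrease $x_i$.
\end{observation}
\begin{proof}
Let the two types have values $t<t'$ and allocations $x_i,x_i'$. Adding their incentive constraints gives $(t'-t)(x_i'-x_i)\ge0$.
\end{proof}

\subsection{Properties of Valuations over Signals}

For $R\subseteq[n]$, let $\s^R$ be the profile that agrees with $\s$ on $R$ and is $0$ elsewhere. We write $\bar R=[n]\setminus R$, $R+i=R\cup\{i\}$ and $R-i=R\setminus\{i\}$.

\begin{definition}
A valuation $v$ is
\begin{itemize}
\item \emph{linear} if $v(\s)=\sum_ja_js_j$ with all $a_j\ge0$;
\item \emph{SOS} if, for all $j$ and $s_j'\ge s_j$, the difference $v(s_j',\s_{-j})-v(s_j,\s_{-j})$ is non-increasing in $\s_{-j}$;
\item \emph{$d$-self-bounding}, for $d\ge1$, if $\sum_j\big(v(\s)-v(0_j,\s_{-j})\big)\le d\,v(\s)$ for all $\s$;
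\item \emph{subadditive} if $v(\s)\le v(\s^R)+v(\s^{\bar R})$ for all $\s$ and $R$.
\end{itemize}
\end{definition}

Linear valuations are SOS. SOS valuations are subadditive and, being monotone, $1$-self-bounding~\cite{EFGMM}. The next definition lets us treat all these classes together.

\begin{definition}[Proxies]
A class of valuations has \emph{$(d,\rho)$-proxies} if to each $v$ in the class we can assign a monotone $d$-self-bounding valuation $\tilde v$ with $v/\rho\le\tilde v\le v$.
\end{definition}

Let $R_p$ contain each bidder independently with probability $p$, and put $g(p)=\E v(\s^{R_p})$. Differentiating this polynomial one coordinate at a time gives
\begin{equation}\label{eq:russo}
p\,g'(p)=\E\sum_j\big(v(\s^{R_p})-v(\s^{R_p-j})\big).
\end{equation}

\begin{lemma}\label{lem:sample}
If $v$ is $d$-self-bounding, then $\E v(\s^{R_{1-\varepsilon}+i})\ge(1-d\varepsilon)\,v(\s)$ for all $i$ and $\varepsilon\in(0,1)$.
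\end{lemma}
\begin{proof}
By~\eqref{eq:russo}, $pg'(p)\le d\,g(p)$, so $g(p)/p^d$ is non-increasing. Hence $g(1-\varepsilon)\ge(1-\varepsilon)^dg(1)\ge(1-d\varepsilon)v(\s)$. Adding $i$ to the set can only increase the value.
\end{proof}

\section{Main Ideas of Our Techniques}\label{sec:ideas}

\paragraph{Starting point: public valuations.}
The mechanism of~\cite{EFFGK} picks a random set $A$ of \emph{active} bidders and maximizes welfare among them using the estimates $u_i=v_i(\s^{\bar A+i})$. With private valuations this fails, since bidder $i$ can report a function that inflates $u_i$ and leaves $v_i(\s)$ unchanged.

\paragraph{Why no repair gives a constant.}
A bidder who lowers her signal hurts those who rely on it. If she also changes her function so that her own value rises slightly, the mechanism must keep serving her. The same change lets her choose whose signals she will rely on next. We schedule such changes in a group of $k$ bidders so that almost all of the group's value disappears within $\tilde O(k)$ steps, whichever members are asked to move. A mechanism that serves many members of a valuable group must then also serve a far larger number of less valuable groups, and it cannot serve them all.

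\paragraph{First attempt: trimming.}
If each bidder is active with a small probability $\varepsilon$, then $u_i$ is close to $v_i(\s)$ for most sets $A$. So we can compute $i$'s allocation for every $A$ from a slightly reduced $v_i(\s)$, discard a small fraction of the sets that are best for her, and average. This is truthful and feasible. However, it may discard all the welfare. If the winners must come from one of many pairs, a welfare maximizer picks a pair with both members active. Bidder $i$ then wins only in the rare event that her partner is active, and trimming removes this event.

\paragraph{Second attempt: budgets from a sampled market.}
We need each winner to do well for a constant fraction of the sets $A$ that contain her. We give the active bidders budgets and use the proportionally fair allocation, which reacts only mildly to who else is present. The budgets are read off a \emph{reference market} simulated on the inactive bidders, in which each bidder cares about the geometric mean of her allocation over hypothetical active sets. One problem remains. Making $i$ active removes her signal from the reference market and perturbs her price. Demand is very sensitive to price, so her budget may be far off.

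\paragraph{Final solution: random discounts.}
Each active bidder's value is multiplied by $e^{-\theta}$ for a random $\theta$. Up to an additive error proportional to $1/\theta^2$, the perturbation changes her demand no more than a further change of $\theta$ in her discount. We draw $\theta$ from the powers of $1/3$ with probability proportional to $\theta^3$. Then $\E[1/\theta^2]$ is bounded, and tripling $\theta$ changes expected demand by only a constant factor.

\section{An $\tilde\Omega(\log n)$ Lower Bound for Linear Valuations}\label{sec:lb}

\begin{theorem}\label{thm:lb}
For every $k\ge2$ there is a downward-closed environment with $n=2^{O(k\log^3k)}$ bidders and feasible sets of size at most $k$, in which no truthful mechanism for private linear valuations and signals in $[0,1]$ is better than a $(k/8)$-approximation.
\end{theorem}

The bidders are split into groups of size $k$, and a set is feasible if it lies within one group. Each valuation depends only on the signals in its own group. We first describe the types of one group, whose members we call $1,\dots,k$. Let
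\[
h=1+\sum_{r=1}^{k-1}\frac1r,\qquad L=\big\lceil kh\,(1+2\ln(2k))\big\rceil,\qquad \zeta=2^{1/(L+1)}.
\]

A \emph{state} consists of positive signals $\s$, linear valuations, and an ordered list of the $k$ members. For $i\ne j$, let $\mathrm{pos}_j(i)\in[k-1]$ be the position of $i$ in the list once $j$ is deleted. To \emph{anchor $j$ at $t$} is to replace her valuation by
\[
v_j(\s')=\frac th\bigg(\frac{s_j'}{s_j}+\sum_{i\ne j}\frac1{\mathrm{pos}_j(i)}\cdot\frac{s_i'}{s_i}\bigg),
\]
where $\s$ and the list are the current ones. Her value is then exactly $t$. The coefficients stay fixed until she is anchored again.

In the initial state all signals are $1$, the list is $1,\dots,k$, and every member is anchored at $1$. Member $i$ may \emph{move} if she is not first in the list and her current value $t$ is at least $1/k$. The move halves $s_i$, brings $i$ to the front of the list, and then anchors her at $\zeta t$. A move of $i$ changes no type but her own, and strictly increases her value.

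\begin{lemma}\label{lem:depth}
Every sequence of moves from the initial state has length at most $L$, and all values along it are at most $2$.
\end{lemma}

We first derive the theorem from the lemma.

\begin{proof}[Proof of Theorem~\ref{thm:lb}]
Let $\mathcal T$ be the tree of all sequences of moves, and write $\tau i$ for the child of $\tau$ obtained when $i$ moves. By Lemma~\ref{lem:depth}, $|\mathcal T|\le\sum_{\ell=0}^L(k-1)^\ell\le k^L$. Take $k^L$ groups, so that $n=k^{L+1}=2^{O(k\log^3k)}$. Give each group the types at an independent, uniformly random node of $\mathcal T$. With probability at least $1-1/e$ some group is at the root. Hence $\E[\OPT]\ge(1-1/e)k$.

Fix a truthful mechanism. Conditioned on group $G$ being at node $\tau$, let $x_{G,i}(\tau)$ be the probability that its member $i$ is served, and let $Z_G(\tau)$ be the probability that at least one of its members is served. Only one group is served at a time, so
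\begin{equation}\label{eq:onegroup}
\sum_G\frac1{|\mathcal T|}\sum_{\tau\in\mathcal T}Z_G(\tau)\le1.
\end{equation}
If $i$ may move at $\tau$, then Observation~\ref{obs:nec}, averaged over the types of the other groups, gives
\[
x_{G,i}(\tau)\le x_{G,i}(\tau i)\le Z_G(\tau i).
\]
The members who may not move have total value at most $3$: the first in the list has value at most $2$, and each of the others has value below $1/k$. So the expected welfare from $G$, conditioned on $\tau$, is at most
\[
3Z_G(\tau)+2\sum_{\tau'\text{ a child of }\tau}Z_G(\tau').
\]
Every node has at most one parent. By~\eqref{eq:onegroup}, the expected total welfare is therefore at most $5$. The ratio is at least $(1-1/e)k/5\ge k/8$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:depth}]
A member's value rises only when she moves, and then by the factor $\zeta$. During the first $L+1$ moves these factors multiply to at most $2$. It remains to rule out a sequence of $L+1$ moves.

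Consider a move of $i$ made when $r\ge1$ members are ahead of her, and let $j$ be one of them. Member $i$ has not moved since $j$ was last anchored, for otherwise she would be ahead of $j$. Thus, since that time, $s_i$ has not changed, $j$ has been ahead of $i$, and the number of members ahead of $i$ has not decreased. In particular, $\mathrm{pos}_j(i)\le r$ held at that anchoring. The value of $j$ has not risen since then, so the term of $s_i$ makes up at least a $1/(hr)$ fraction of it. The move therefore multiplies $j$'s value by at most $1-1/(2hr)\le e^{-1/(2hr)}$. Charge $1/(hr)$ to each such $j$. Every move distributes a total charge of $1/h$.

Now fix $j$. If she ever moves, let $\chi$ be the charge she receives before her last move. Her value just before that move is at least $1/k$ and at most $2e^{-\chi/2}$, so $\chi\le2\ln(2k)$. After her last anchoring, each $i$ charges her at most once, since $i$ then stays ahead of her. This charge is at most $1/(h\,\mathrm{pos}_j(i))$, with the position taken at that anchoring, and these amounts sum to less than $1$.

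Summing over $j$ gives $(L+1)/h\le k(1+2\ln(2k))$, which contradicts the choice of $L$.
\end{proof}

\begin{corollary}\label{cor:lb}
For private linear valuations, the best truthful ratio over downward-closed environments is
\begin{enumerate}
\item[(a)] $\Omega(\log n/(\log\log n)^3)$ with $n$ bidders;
\item[(b)] $\Theta(k)$ when feasible sets have size at most $k$ (and the same holds for SOS valuations);
\item[(c)] $\Omega(m^{1/3}/\log m)$ for single-minded bidders with public bundles over $m$ items.
\end{enumerate}
\end{corollary}
\begin{proof}
For (a), take the largest $k$ with $k^{L+1}\le n$ and pad with bidders of value $0$. The upper bound in (b) follows by running the single-item mechanism of~\cite{EFGMM} to serve one bidder. For (c) we use random partitions, as in~\cite{Nisan}. Independently for each group, put each item in the bundle of a uniformly random member. Two bidders from different groups get disjoint bundles with probability $(1-k^{-2})^m$, which is below $n^{-2}$ if $m>2k^2\ln n$. So some choice of bundles over $O(k^3\log^3k)$ items realizes our environment exactly.
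\end{proof}

\section{$O(\log n)$-Approximation for Downward-Closed Environments}\label{sec:ub}

\begin{theorem}\label{thm:ub}
Fix a downward-closed environment, a class of valuations with $(d,\rho)$-proxies, and $\alpha\in(0,1/2]$. There is a truthful mechanism with approximation ratio
\[
O\Big(\frac d\alpha\cdot\rho^{1+1/\alpha}\cdot n^{2\alpha}\Big).
\]
In particular, $d$-self-bounding valuations admit an $O(d\log n)$-approximation. SOS valuations admit an $O(\log n)$-approximation that makes $O(n\log^6n)$ value queries.
\end{theorem}

We assume that every singleton is feasible. If $\{i\}\notin\I$, we add it and replace $v_i$ by $0$, and the mechanism below then never serves $i$. Set
\[
\delta=10^{-4},\qquad\varepsilon=\delta\alpha/d,\qquad\Theta=\{1,3^{-1},\dots,3^{-T}\},
\]
where $T$ is the least integer with $3^{-T}\le\alpha$. Let $\pi$ be the distribution on $\Theta$ with $\pi(\theta)$ proportional to $\theta^3$. Since $\pi(\theta)\le\theta^3$,
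\begin{equation}\label{eq:moment}
\E_{\theta\sim\pi}[\theta^{-2}]\le3/2.
\end{equation}
A \emph{draw} $\omega$ gives each bidder an independent status. With probability $\varepsilon\pi(\theta)$, bidder $i$ is \emph{active with discount $\theta$}, which we write as $\omega_i=\theta$. With probability $1-\varepsilon$ she is inactive. We write $A$ for the set of active bidders.

\subsection{Fair Allocations and the Reference Market}

For a budget vector $c\in\R_+^n$, the \emph{fair allocation} $y(c)$ maximizes $\sum_{j:c_j>0}c_j\ln y_j$ over $P$ and has $y_j=0$ whenever $c_j=0$. It is unique, and $y_j(c)>0$ when $c_j>0$. The \emph{price} of $j$ is $q_j(c)=c_j/y_j(c)$, or $0$ if $c_j=0$. Write $|c|=\sum_jc_j$ and $H(c,c')=\sum_j\big(\sqrt{c_j}-\sqrt{\smash[b]{c_j'}}\big)^2$.

\begin{lemma}\label{lem:fair}
Fair allocations have the following properties.
\begin{enumerate}
\item[(a)] $q(c)\cdot z\le|c|$ for all $z\in P$.
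\item[(b)] Both $y_i(\beta,c_{-i})$ and $q_i(\beta,c_{-i})$ are non-decreasing in $\beta$.
\item[(c)] For $\beta>0$, we have $\big(\ln y_i(\beta,c_{-i})-\ln y_i(\beta,c'_{-i})\big)^2\le H(c_{-i},c'_{-i})/\beta$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (a) is the first-order condition for $y(c)$, and it is tight at $z=y(c)$. Let $(y,q)$ and $(y',q')$ correspond to budget vectors $c$ and $c'$. Applying (a) twice gives
\[
\sum_j(q_j-q_j')(y_j-y_j')\ge0.
\]
If $c_j,c_j'>0$, the $j$-th term equals $c_j+c_j'-c_jt_j-c_j'/t_j$ with $t_j=y_j'/y_j$. By the AM--GM inequality this is at most $(\sqrt{c_j}-\sqrt{\smash[b]{c_j'}})^2$. If either budget is $0$, the same bound holds with equality.

For (b), let $c$ and $c'$ differ only in that $c_i<c_i'$. Then $(q_i-q_i')(y_i-y_i')\ge0$ and $q_iy_i<q_i'y_i'$, so neither factor decreases. For (c), let $c_i=c_i'=\beta$. Then $\beta(t_i+1/t_i-2)\le H(c_{-i},c'_{-i})$, and $(\ln t)^2\le t+1/t-2$ for all $t>0$.
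\end{proof}

A \emph{plan} is an array $b=(b_{i\theta})\in\R_+^{[n]\times\Theta}$. In a draw $\omega$ it induces the budget vector $b[\omega]$, which gives $b_{i\omega_i}$ to each active $i$ and $0$ to the others. For any array $a$, put $\langle a\rangle=\varepsilon\sum_{i,\theta}\pi(\theta)a_{i\theta}$. Operations on arrays are entrywise. For plans, define
\[
H(b,b')=\big\langle(\sqrt b-\sqrt{b'})^2\big\rangle=\E_\omega H(b[\omega],b'[\omega]).
\]
If bidder $i$ spends $\beta>0$ against the plan $b$, the geometric mean of her allocation is
\[
X_i(\beta;b)=\exp\E_\omega\ln y_i\big(\beta,b[\omega]_{-i}\big).
\]
By Lemma~\ref{lem:fair}(b), $\ln X_i$ is a non-decreasing, $1$-Lipschitz function of $\ln\beta$. Hence
\[
\lambda_i(\beta;b)=\ln\beta-(1-\alpha)\ln X_i(\beta;b),
\]
as a function of $\ln\beta$, has all its difference quotients in $[\alpha,1]$. For $u>0$, the \emph{demand} $D_i(u;b)$ is the unique $\beta$ with $\lambda_i(\beta;b)=\ln u$, that is, with $\beta=u\,X_i(\beta;b)^{1-\alpha}$. We set $D_i(0;b)=0$.

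\begin{lemma}\label{lem:demand}
The demand is non-decreasing in $u$. For all plans $b,b'$, all $u\ge0$ and all $\theta>0$:
\begin{enumerate}
\item[(a)] $D_i(e^{-\theta}u;b)\ge e^{-\theta/\alpha}D_i(u;b)$;
\item[(b)] $D_i(e^{-\theta}u;b')\le D_i(u;b)+H(b,b')/\theta^2$;
\item[(c)] $\E_{\theta\sim\pi}D_i(e^{-\theta}u;b)\le35\,\E_{\theta\sim\pi}D_i(e^{-3\theta}u;b)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Monotonicity and (a) follow from the bound on the difference quotients of $\lambda_i$.

For (b), let $\beta=D_i(e^{-\theta}u;b')$ and suppose that $\beta>H(b,b')/\theta^2$. Lemma~\ref{lem:fair}(c) and the Cauchy--Schwarz inequality give
\[
|\lambda_i(\beta;b)-\lambda_i(\beta;b')|\le\sqrt{H(b,b')/\beta}\le\theta.
\]
Thus $\lambda_i(\beta;b)\le\ln u$, which means $\beta\le D_i(u;b)$.

For (c), let $\phi(\theta)=D_i(e^{-\theta}u;b)$. If $\theta\in\Theta$ and $\theta\ne3^{-T}$, then $\theta'=\theta/3\in\Theta$ and $\pi(\theta)\phi(\theta)=27\pi(\theta')\phi(3\theta')$. If $\theta=3^{-T}\le\alpha$, then $\phi(\theta)\le e^2\phi(3\theta)$ by (a). Sum over $\theta$ and use $27+e^2\le35$.
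\end{proof}

We now define the reference market. A \emph{policy} picks a point $y^\omega\in P$ for every draw. Let $Q$ be the set of arrays $r\ge0$ for which some policy satisfies
\[
r_{i\theta}\le\exp\E[\ln y_i^\omega\mid\omega_i=\theta]\qquad\text{for all }i,\theta.
\]
Geometric means are continuous and concave, so $Q$ is compact and convex. It contains the array with all entries $1/n$. For weights $w\in\R_+^n$, let
\[
\Phi(w)=\max_{r\in Q}\ \varepsilon\sum_{i,\theta}\pi(\theta)\,e^{-\theta}w_i\,r_{i\theta}^{1-\alpha}.
\]
Let $r(w)$ be the maximizer that vanishes where $w_i=0$. It is unique by strict concavity. It is positive where $w_i>0$, because $t^{1-\alpha}$ has infinite slope at $0$. The \emph{market plan} $b(w)$ is given by $b_{i\theta}(w)=e^{-\theta}w_i\,r_{i\theta}(w)^{1-\alpha}$, so that $\langle b(w)\rangle=\Phi(w)$.

\begin{lemma}\label{lem:market}
Let $b=b(w)$ and $r=r(w)$.
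\begin{enumerate}
\item[(a)] If $w_i>0$, then $r_{i\theta}=X_i(b_{i\theta};b)$. Hence $b_{i\theta}=D_i(e^{-\theta}w_i;b)$ for all $i$ and $\theta$.
\item[(b)] If $w'\le w$, then $H(b,b(w'))\le(\Phi(w)-\Phi(w'))/\alpha$.
\end{enumerate}
\end{lemma}
\begin{proof}
All arrays are restricted to the bidders with $w_i>0$.

(a) The policy $\omega\mapsto y(b[\omega])$ shows that $\hat r_{i\theta}=X_i(b_{i\theta};b)$ defines a point of $Q$. This policy maximizes $\sum_ib[\omega]_i\ln y_i$ in every draw, so $\langle b\ln\hat r\rangle\ge\langle b\ln r\rangle$. The objective value of $\hat r$ is therefore
\[
\big\langle b\,(\hat r/r)^{1-\alpha}\big\rangle\ge\langle b\rangle+(1-\alpha)\big\langle b\ln(\hat r/r)\big\rangle\ge\Phi(w).
\]
By uniqueness, $\hat r=r$.

(b) Let $b'=b(w')$, $r'=r(w')$, $t=b'/b$ and $a=\alpha/(1-\alpha)$. The first-order condition at $r$ gives $\langle b\,r'/r\rangle\le\langle b\rangle$. Since $w'\le w$, we have $t\le(r'/r)^{1-\alpha}$, and so
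\[
r'/r\ge t^{1+a}\ge t+a\,t\ln t\ge t+a\big(t-1+(\sqrt t-1)^2\big).
\]
The last step uses $\ln\sqrt t\ge1-1/\sqrt t$, and the chain also holds at $t=0$. Multiplying by $b$ and summing gives
\[
\langle b\rangle\ge\langle b'\rangle+a\big(\langle b'\rangle-\langle b\rangle+H(b,b')\big).
\]
This is the claim, because $(1+a)/a=1/\alpha$.
\end{proof}

\subsection{The Sampled Market Mechanism}

\begin{center}
\fbox{\begin{minipage}{0.94\textwidth}
\textbf{Sampled Market (SM) Mechanism.}
\begin{enumerate}
\item Collect the reports $(\s,\vals)$, and let $\tilde v_j$ be the proxy of $v_j$.
\item For each $A\subseteq[n]$, let $w_j^A=\tilde v_j(\s^{\bar A})$ for $j\notin A$ and $w_j^A=0$ for $j\in A$. Let $b^A=b(w^A)$.
\item For each draw $\omega$, with active set $A$, give inactive bidders the budget $c_j=0$. For $j\in A$, let
\[
u_j=\tilde v_j(\s^{\bar A+j}),\qquad c_j=D_j\big(e^{-2\omega_j}u_j;\,b^A\big).
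\]
\item For each draw $\omega$ and each $i\in A$, let
\[
\hat c_i=D_i\big(e^{-2\omega_i-\alpha}\,v_i(\s)/\rho;\,b^A\big),\qquad Y_i(\omega)=y_i(\hat c_i,c_{-i}).
\]
\item For each $i$, let
\[
x_i=\varepsilon\sum_{\theta\in\Theta}\pi(\theta)\,\min_\chi\ \E[\chi(\omega)Y_i(\omega)\mid\omega_i=\theta],
\]
where $\chi$ ranges over $[0,1]$-valued functions with $\E[\chi\mid\omega_i=\theta]\ge1-2\delta$.
\item Serve a random feasible set with marginals $x$, and charge as in Proposition~\ref{prop:suff}.
\end{enumerate}
\end{minipage}}
\end{center}

We use a star for the market with no active bidders: $w_i^*=\tilde v_i(\s)$, $b^*=b(w^*)$, $r^*=r(w^*)$ and $\Phi^*=\Phi(w^*)$.

\begin{lemma}\label{lem:truthful}
The SM Mechanism is EPIC-IR.
\end{lemma}
\begin{proof}
If $i\in A$, then neither $b^A$ nor any $u_j$ with $j\in A-i$ involves $s_i$ or $v_i$. So $Y_i(\omega)$ depends on $i$'s report only through the number $v_i(\s)$. It is non-decreasing in this number by Lemmas~\ref{lem:demand} and~\ref{lem:fair}(b). Step 5 preserves both properties, and Proposition~\ref{prop:suff} applies.
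\end{proof}

\begin{lemma}\label{lem:feasible}
The SM Mechanism is feasible, that is, $x\in P$.
\end{lemma}
\begin{proof}
Call a draw with $i\in A$ \emph{bad for $i$} if $u_i<e^{-\alpha}w_i^*$. Conditioned on $\omega_i=\theta$, the variable $w_i^*-u_i$ is non-negative, and its mean is at most $d\varepsilon w_i^*$ by Lemma~\ref{lem:sample}. By Markov's inequality, the draw is bad with conditional probability at most $d\varepsilon/(1-e^{-\alpha})\le2\delta$.

In any other draw, $u_i\ge e^{-\alpha}v_i(\s)/\rho$. Then $\hat c_i\le c_i$, and so $Y_i\le y_i(c)$. Taking $\chi$ to be the indicator of these draws gives $x_i\le\E_\omega y_i(c)$. The vector $\E_\omega y(c)$ lies in $P$, hence so does $x$.
\end{proof}

\subsection{The Welfare of the SM Mechanism}

We may assume $\OPT>0$. Let $\OPT^*=\max_{I\in\I}\sum_{i\in I}w_i^*$. The policy that always serves a maximizing set shows that
\begin{equation}\label{eq:phi}
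\Phi^*\ge\varepsilon\,\OPT^*/e\ge\varepsilon\,\OPT/(e\rho).
\end{equation}
For an active bidder $i$ in a draw $\omega$, abbreviate $b_i^*=b^*_{i\omega_i}$ and $r_i^*=r^*_{i\omega_i}$. Put
\[
\xi=(1500n)^{-2},\qquad\Lambda=2\cdot10^{-6}\,e^{-1}\rho^{-1/\alpha}\xi^\alpha.
\]
The main lemma says that the welfare stays large even if each bidder's contribution in each draw is capped. Trimming can then do little damage.

\begin{lemma}\label{lem:key}
$\displaystyle\E_\omega\sum_{i\in A}\min\{w_i^*Y_i,\ \Lambda b_i^*\}\ge\Lambda\Phi^*/250.$
\end{lemma}

The proof uses two lemmas. The first compares the budgets computed from the sample with those of the full market. The second provides a feasible allocation to compare against.

\begin{lemma}\label{lem:budgets}
$\E_\omega|c|\le2\Phi^*$, and $\E_\omega\sum_{i\in A}\min\{c_i,2b_i^*\}\ge\Phi^*/50$.
\end{lemma}

\begin{lemma}\label{lem:comparator}
There is a policy $z^\omega$ with $\E[\,r^*_{i\theta}/z_i^\omega\mid\omega_i=\theta\,]\le2$ whenever $b^*_{i\theta}>0$.
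\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:key}]
Give each pair $(\omega,i)$ with $i\in A$ and $b_i^*>0$ the mass $\Pr[\omega]\,b_i^*/\Phi^*$. These masses sum to $1$. On this probability space define
\[
\mu=\frac{\min\{c_i,2b_i^*\}}{2b_i^*}\in[0,1],\qquad U=\frac{q_i(c)\,z_i^\omega}{b_i^*},\qquad V=\frac{r_i^*}{z_i^\omega}.
\]
The mean of $\mu$ is at least $1/100$ by Lemma~\ref{lem:budgets}. The mean of $U$ is at most $\E|c|/\Phi^*\le2$ by Lemmas~\ref{lem:fair}(a) and~\ref{lem:budgets}. The mean of $V$ is at most $2$ by Lemma~\ref{lem:comparator}. Also, $w_i^*\le\OPT^*$ for every $i$, so by~\eqref{eq:phi} the event $r_i^*<\xi$ has probability at most
\[
\varepsilon n\,\OPT^*\xi^{1-\alpha}/\Phi^*\le e\,n\sqrt\xi\le1/500.
\]
Thus the event $\mathcal G=\{U\le1000,\ V\le1000,\ r_i^*\ge\xi\}$ fails with probability at most $3/500$. The mean of $\mu\mathbf 1_{\mathcal G}$ is therefore at least $1/100-3/500=1/250$.

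It remains to show that $w_i^*Y_i\ge\Lambda\mu b_i^*$ on $\mathcal G$, since the minimum in the lemma is then at least $\Lambda\mu b_i^*$. We may assume $c_i>0$. As $u_i\le v_i(\s)$, Lemma~\ref{lem:demand}(a) gives $\hat c_i\ge e^{-1}\rho^{-1/\alpha}c_i$. By Lemma~\ref{lem:fair}(b), it follows that $Y_i\ge e^{-1}\rho^{-1/\alpha}y_i(c)$. On $\mathcal G$ we have
\[
y_i(c)=\frac{c_i}{q_i(c)}\ge\frac{2\mu b_i^*}{q_i(c)}=\frac{2\mu r_i^*}{UV}\ge2\cdot10^{-6}\mu r_i^*
\qquad\text{and}\qquad
w_i^*r_i^*\ge b_i^*(r_i^*)^\alpha\ge b_i^*\xi^\alpha.
\]
Combining these three bounds finishes the proof.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:budgets}]
We first bound how far the market moves. By Lemma~\ref{lem:sample}, $\E w_j^A\ge(1-\varepsilon)(1-d\varepsilon)w_j^*\ge(1-2d\varepsilon)w_j^*$. Evaluating the objective of $\Phi(w^A)$ at $r^*$, and then using $w^A\le w^*$ and Lemma~\ref{lem:market}(b), we get
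\begin{equation}\label{eq:global}
(1-2d\varepsilon)\Phi^*\le\E\Phi(w^A)\le\Phi^*,\qquad\E H(b^*,b^A)\le2\delta\Phi^*.
\end{equation}
Next fix $A$. For each $j$, self-bounding gives $\sum_{i\notin A}(w_j^A-w_j^{A+i})\le(d+1)w_j^A$, where the extra $w_j^A$ comes from $i=j$. Evaluating the objective of each $\Phi(w^{A+i})$ at $r(w^A)$ gives $\sum_{i\notin A}(\Phi(w^A)-\Phi(w^{A+i}))\le(d+1)\Phi(w^A)$. So, by Lemma~\ref{lem:market}(b),
\begin{equation}\label{eq:local}
\sum_{i\notin A}H(b^A,b^{A+i})\le2d\,\Phi^*/\alpha.
\end{equation}

Now consider a draw and an active bidder $i$ with $\omega_i=\theta$. Note that $u_i=w_i^{A-i}$. Define
\[
g_i=D_i(e^{-\theta}u_i;b^{A-i}),\quad g_i^-=D_i(e^{-3\theta}u_i;b^{A-i}),\quad\kappa_i=\frac{H(b^{A-i},b^A)}{\theta^2},\quad\eta_i=\big(\sqrt{g_i}-\sqrt{b_i^*}\big)^2.
\]
By Lemma~\ref{lem:market}(a), $g_i=b_{i\theta}^{A-i}$. Two applications of Lemma~\ref{lem:demand}(b) give $g_i^--\kappa_i\le c_i\le g_i+\kappa_i$. Moreover, $g_i^-\le g_i\le2b_i^*+2\eta_i$. Therefore
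\begin{equation}\label{eq:sandwich}
c_i\le g_i+\kappa_i,\qquad\min\{c_i,2b_i^*\}\ge g_i^--\kappa_i-2\eta_i.
\end{equation}

Each of the four quantities is a function of $(i,\omega_i,A-i)$. For any such function $F$, independence of the statuses gives
\[
\E_\omega\sum_{i\in A}F(i,\omega_i,A-i)=\frac\varepsilon{1-\varepsilon}\,\E_A\sum_{i\notin A}\E_{\theta\sim\pi}F(i,\theta,A).
\]
We apply this identity four times, using $2d\varepsilon\le\delta$:
\begin{align*}
\E\sum_{i\in A}g_i&=\frac{\E\Phi(w^A)}{1-\varepsilon}\in\big[(1-\delta)\Phi^*,(1+\delta)\Phi^*\big]&&\text{(by \eqref{eq:global})},\\
\E\sum_{i\in A}g_i^-&\ge\frac1{35}\E\sum_{i\in A}g_i&&\text{(by Lemma~\ref{lem:demand}(c))},\\
\E\sum_{i\in A}\kappa_i&\le\frac\varepsilon{1-\varepsilon}\cdot\frac32\cdot\frac{2d\,\Phi^*}\alpha\le4\delta\Phi^*&&\text{(by \eqref{eq:moment} and \eqref{eq:local})},\\
\E\sum_{i\in A}\eta_i&\le\frac{\E H(b^*,b^A)}{1-\varepsilon}\le3\delta\Phi^*&&\text{(by \eqref{eq:global})}.
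\end{align*}
Substituting into~\eqref{eq:sandwich} proves both claims, since $1+5\delta\le2$ and $(1-\delta)/35-10\delta\ge1/50$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:comparator}]
On a finite product probability space, let $\omega'$ be obtained from $\omega$ by resampling each coordinate independently with probability $1/2$. Write $Nf(\omega)=\E[f(\omega')\mid\omega]$. Every positive function $f$ satisfies
\begin{equation}\label{eq:rh}
\E[1/Nf]\le\exp(-\E\ln f).
\end{equation}
This is a case of reverse hypercontractivity~\cite{MOS}, and we include a proof.

With one coordinate, scale $f$ so that $\E f=1$. Then $Nf=(1+f)/2$. The function $1-\ln t+(t-1)/2-2/(1+t)$ and its derivative vanish at $t=1$. It is convex on $t>0$ because $(1+t)^3\ge4t^2$, so it is non-negative. Hence $\E[2/(1+f)]\le1-\E\ln f\le\exp(-\E\ln f)$.

With more coordinates, write $N=N_1N_2$, where index $1$ refers to the first coordinate and index $2$ to the rest. The one-coordinate case, H\"older's inequality and induction give, in this order,
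\[
\mathbb E_2\mathbb E_1\frac1{N_1N_2f}\le\mathbb E_2\exp\Big(\mathbb E_1\ln\frac1{N_2f}\Big)\le\exp\Big(\mathbb E_1\ln\mathbb E_2\frac1{N_2f}\Big)\le\exp(-\E\ln f).
\]

Now let $z^\omega=\E[\,y(b^*[\omega'])\mid\omega\,]\in P$. Fix $i$ and $\theta$ with $b^*_{i\theta}>0$, and let $f(\omega_{-i})=y_i(b^*_{i\theta},b^*[\omega]_{-i})$. By Lemma~\ref{lem:market}(a), $\exp\E\ln f=r^*_{i\theta}$. If $\omega_i=\theta$, then $z_i^\omega\ge\frac12Nf(\omega_{-i})$, since coordinate $i$ is kept with probability $1/2$. The lemma follows from~\eqref{eq:rh}.
\end{proof}

\subsection{Polynomially Many Queries}

As stated, the mechanism examines every draw. For SOS valuations a small sample of draws suffices, and truthfulness and feasibility remain exact.

\begin{lemma}\label{lem:queries}
For SOS valuations and $n\ge8$, take $\tilde v=v$, $d=\rho=1$ and $\alpha=1/\ln n$. There is a truthful, feasible mechanism that makes $O(n\log^6n)$ value queries and has expected welfare at least $(1/250-6\delta)\Lambda\Phi^*$.
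\end{lemma}
\begin{proof}
Before seeing the reports, sample $M=\lceil\ln n/(\varepsilon^2\min_\theta\pi(\theta))\rceil=O(\log^6n)$ independent draws. Let $K_{i\theta}$ be the maximum, over $j\ne i$, of the number of sampled draws in which $\omega_i=\theta$ and $j$ is active. Replace step 5 as follows. For each $\theta$, list the numbers $Y_i(\omega)$ over the sampled draws with $\omega_i=\theta$, and delete the $\lfloor2K_{i\theta}/\alpha\rfloor$ largest (or all, if there are fewer). Let $x_i$ be the sum of the remaining numbers over all $\theta$, divided by $M$. This takes $n(M+1)$ queries, and it is truthful by the proof of Lemma~\ref{lem:truthful}.

For feasibility, fix $i$ and let $a_j=v_i(\s^{[j]})-v_i(\s^{[j-1]})\ge0$. Then $\sum_ja_j\le v_i(\s)$. Restoring the signals of $A-i$ in increasing order and using SOS gives $v_i(\s)-u_i\le\sum_{j\in A-i}a_j$. Summed over the sampled draws with $\omega_i=\theta$, the right-hand side is at most $K_{i\theta}v_i(\s)$. A bad draw contributes more than $\alpha v_i(\s)/2$ to the left-hand side, so at most $\lfloor2K_{i\theta}/\alpha\rfloor$ of these draws are bad. As in Lemma~\ref{lem:feasible}, $x$ is then dominated by the sample average of $y(c)$, which lies in $P$.\footnote{If a bidder's answers produce more bad draws than this, they fit no SOS function, and she is neither served nor charged. This keeps the allocation feasible for arbitrary answers and creates no profitable deviation.}

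Finally, $K_{i\theta}$ is the maximum of fewer than $n$ binomial variables with mean $\nu=M\varepsilon^2\pi(\theta)\ge\ln n$. Hence
\[
\E K_{i\theta}\le\ln\E e^{K_{i\theta}}\le\ln n+(e-1)\nu\le3\nu.
\]
The expected number of deletions for $(i,\theta)$ is thus at most $6\delta\cdot M\varepsilon\pi(\theta)$. Cap each $w_i^*Y_i$ at $\Lambda b_i^*$. The deletions then cost at most $6\delta\Lambda\Phi^*$ in expectation, and Lemma~\ref{lem:key} gives the claim.
\end{proof}

\subsection{Putting It All Together}

\begin{proof}[Proof of Theorem~\ref{thm:ub}]
The SM Mechanism is truthful and feasible by Lemmas~\ref{lem:truthful} and~\ref{lem:feasible}. Every $\chi$ allowed in step 5 satisfies
\[
\E[\chi\,w_i^*Y_i\mid\omega_i=\theta]\ge\E\big[\min\{w_i^*Y_i,\Lambda b^*_{i\theta}\}\mid\omega_i=\theta\big]-2\delta\Lambda b^*_{i\theta}.
\]
Sum over $i$ and $\theta$ with weights $\varepsilon\pi(\theta)$. By Lemma~\ref{lem:key},
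\[
\sum_iv_i(\s)x_i\ge\sum_iw_i^*x_i\ge(1/250-2\delta)\Lambda\Phi^*.
\]
Since $\alpha\le1/2$, we have $\Lambda=\Omega(\rho^{-1/\alpha}n^{-2\alpha})$. Together with~\eqref{eq:phi} and $\varepsilon=\delta\alpha/d$, this gives the stated ratio. A $d$-self-bounding valuation is its own proxy with $\rho=1$, and $\alpha=\min\{1/2,1/\ln n\}$ then gives $O(d\log n)$. The query bound is Lemma~\ref{lem:queries}, with dummy bidders added if $n<8$.
\end{proof}

Corollary~\ref{cor:lb}(a) and Theorem~\ref{thm:ub} prove part 1 of the Main Theorem.

\section{Subadditive Valuations}\label{sec:subadd}

We now prove part 2.

\begin{theorem}\label{thm:subadd}
For private subadditive valuations:
\begin{enumerate}
\item[(a)] every truthful single-item auction for signals in $\R_+$ has approximation ratio $\Omega\big(2^{\sqrt{\log_2n}}\big)$;
\item[(b)] every downward-closed environment admits a truthful $O\big(\sqrt{\log n}\cdot2^{4\sqrt{\log_2n}}\big)$-approximation.
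\end{enumerate}
\end{theorem}

\subsection{The Lower Bound}

We arrange the bidders in levels of falling value and rapidly growing size. A bidder outside the last level can blend into the next level without losing value, so she can win only about as often as a bidder of that level.

\begin{proof}[Proof of Theorem~\ref{thm:subadd}(a)]
Let $n\ge4$, $L=\lfloor\sqrt{\log_2n-1}\rfloor$ and $C=2^L$. Put $n_\ell=C^\ell$ for $0\le\ell<L$ and $n_L=n-\sum_{\ell<L}n_\ell$. Since $n\ge2C^L$, we have $n_L\ge C^L$. A bidder \emph{at level $\ell$} has signal $\ell$ and valuation
\[
\varphi_\ell(\s)=\begin{cases}2a_\ell&\text{if }|\{j:s_j\ge\ell\}|>n_\ell+\dots+n_L,\\ a_\ell&\text{otherwise,}\end{cases}
\qquad\text{where }a_\ell=2^{-\ell}(1+\ell/L).
\]
This function is monotone. It is subadditive because its values lie within a factor $2$ of each other.

Assign the bidders to levels uniformly at random, with exactly $n_\ell$ at level $\ell$. A bidder at level $\ell$ then has value $a_\ell$, so $\OPT\ge a_0=1$. Fix $\ell<L$, pick a uniformly random bidder $i$ at level $\ell$, and change her type to that of level $\ell+1$. Her value becomes $2a_{\ell+1}>a_\ell$, so her allocation does not decrease, by Observation~\ref{obs:nec}. Conditioned on the new profile, $i$ is uniform among the $n_{\ell+1}+1$ bidders at level $\ell+1$. Her expected allocation is therefore at most $1/(n_{\ell+1}+1)$, both after and before the change.

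It follows that, in the original random profile, level $\ell$ receives the item with probability at most $n_\ell/n_{\ell+1}\le1/C$. The expected welfare is at most
\[
\frac1C\sum_{\ell<L}a_\ell+a_L\le\frac4C+\frac2C.
\]
The ratio is thus at least $C/6=\Omega(2^{\sqrt{\log_2n}})$.
\end{proof}

\subsection{The Upper Bound}

A subadditive valuation can be far from self-bounding, as $\varphi_\ell$ shows. Averaging over the sampling rate repairs this. Similar averages serve as potentials in local search~\cite{FW}.

\begin{lemma}\label{lem:proxy}
Subadditive valuations have $(3,4)$-proxies.
\end{lemma}
\begin{proof}
Let $\tilde v(\s)=\int_0^1g(p)\,dp$, where $g(p)=\E v(\s^{R_p})$. This valuation is monotone and at most $v$. The set $R_{1/2}$ has the same distribution as its complement, so subadditivity gives $g(1/2)\ge v(\s)/2$. Since $g$ is non-decreasing, $\tilde v(\s)\ge v(\s)/4$. By~\eqref{eq:russo} and integration by parts,
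\[
\sum_j\big(\tilde v(\s)-\tilde v(0_j,\s_{-j})\big)=\int_0^1p\,g'(p)\,dp=v(\s)-\tilde v(\s)\le3\tilde v(\s).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:subadd}(b)]
By Lemma~\ref{lem:proxy}, Theorem~\ref{thm:ub} applies with $d=3$ and $\rho=4$. Take $\alpha=\min\{1/2,\,1/\sqrt{\log_2n}\}$.
\end{proof}

\end{document}
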